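# Sheet cotype, pure PI unrectifiability and differentiability of Banach space valued maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the Banach spaces $Y$ for which there is a purely PI unrectifiable space on which every $Y$-valued Lipschitz map is differentiable almost everywhere. In analytic dimension $n$, the condition is the Radon-Nikodym property together with a cotype inequality on explicit unions of $n$-dimensional tori. For $n=1$ this inequality is equivalent to superreflexivity. For $n\ge2$ it holds in the trace class. It fails for every $n$ in a reflexive space of type 2, so differentiability for this one target forces PI rectifiability.

## 1. Introduction

A complete metric space with a doubling measure and a Poincaré inequality is called a *PI space*. Cheeger [C] proved that such a space is covered by countably many charts $\varphi\colon X\to\mathbb R^n$ in which each Lipschitz $f\colon X\to\mathbb R$ has, at almost every $z$, an expansion
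$$f(y)-f(z)=D(\varphi(y)-\varphi(z))+o(d(y,z))$$
with a unique linear $D$. Cheeger and Kleiner [CK] obtained the same conclusion for maps into any Banach space with the Radon-Nikodym property (RNP). A space where it holds for all Lipschitz maps into $Y$ is a *$Y$-Lipschitz differentiability space* ($Y$-LDS), and $n$ is its *analytic dimension*.

Whether the Poincaré inequality is necessary for differentiability depends on the target. By Bate-Li [BL] and Eriksson-Bique [E], a space that is a $Y$-LDS for every $Y$ with RNP is *PI rectifiable*: up to a null set, it is a countable union of pieces of PI spaces. As noted in [S], the target $(\bigoplus_k\ell_\infty^k)_{\ell_1}$ alone suffices. On the other hand, Schioppa [S] constructed a purely PI unrectifiable $\ell_2$-LDS. Bate and Wald [BW] then constructed a purely PI unrectifiable $Y$-LDS, of analytic dimension 1, for every superreflexive $Y$. Their examples fail for all other targets.

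This leaves the question, posed in [BW, Section 1], of which targets admit a purely PI unrectifiable $Y$-LDS. We answer it in each analytic dimension.

To state the answer, take rapidly decreasing dyadic numbers $R_1\gg s_1\gg\delta_1\gg R_2\gg\cdots$ and consider
$$T=\Big\{(x,t)\in(\mathbb R/\mathbb Z)^n\times\prod_k\mathbb R/R_k\mathbb Z:\ t_k\in\{0,x_1,\dots,x_n\}+\delta_k\mathbb Z\text{ for all }k\Big\}$$
with the sup distance and its uniform measure. This is a union of flat $n$-tori, which we call sheets. We say that $Y$ has *finite $n$-sheet cotype* if, for some choice of scales and some $q<\infty$, every Lipschitz $F\colon T\to Y$ satisfies
$$\sum_k\left(\frac{\|F(\omega+s_k\mathbf e_k)-F(\omega)\|}{s_k}\right)^q<\infty\quad\text{for a.e. }\omega\in T.$$
Here $\mathbf e_k$ is the direction of $t_k$; see Definition 3.1. The condition is a relative of the metric cotype of Mendel and Naor [MN], with the full torus replaced by a thin subset.

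**Theorem 1.1.** *Let $n\in\mathbb N$ and let $Y$ be a non-zero Banach space. The following are equivalent:*

1. *some $Y$-LDS of analytic dimension $n$ is not PI rectifiable;*
2. *there is a compact purely PI unrectifiable $Y$-LDS of analytic dimension $n$ and non-zero measure;*
3. *$Y$ has RNP and finite $n$-sheet cotype.*

Thus, for $Y$ with RNP, $Y$-valued differentiability implies differentiability for all RNP targets exactly when $Y$ fails to have finite $n$-sheet cotype for every $n$. The condition can be decided by linear methods in many cases.

**Theorem 1.2.**

1. *A purely PI unrectifiable $Y$-LDS of analytic dimension $1$ exists if and only if $Y$ is superreflexive.*
2. *If $Y$ has RNP and is uniformly PL-convex of power type, then one exists in every analytic dimension $n\ge2$. For $\ell_1$ and the trace class $S_1$, the possible dimensions are exactly $n\ge2$.*
3. *For every $q>2$ there is a separable reflexive space $Y$ of type $2$ and cotype $q$ such that every $Y$-LDS is PI rectifiable.*

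The first item shows that the range of targets in [BW] is optimal in analytic dimension 1, and the second that it is not optimal in higher dimensions. By the third, no non-trivial type or finite cotype assumption guarantees an example, short of the Hilbertian case.

### 1.1. Shortcut sheet spaces

To prove that (3) implies (2) in Theorem 1.1, we add shortcuts to a version of $T$ with many transversal directions at each scale. Shortcuts come from Le Donne-Li-Rajala [LLR] and Schioppa [S], and $T$ is a fibre product in the spirit of Laakso [La]. We follow Bate and Wald in combining a capacity estimate with a Borel-Cantelli argument. Their harmonic approximation, which needs uniform convexity, is replaced by the sheet cotype inequality.

### 1.2. Mapping an LDS to a sheet space

The main work is to prove that (1) implies (3). Given an LDS $X$ that is not PI rectifiable, we construct a random map $\Psi$ from a large subset of $X$ to a sheet space. Each point is sent to a uniformly distributed point, and the pointwise Lipschitz constant of $\Psi$ is bounded. Badly connected pairs of points, however, are pulled far apart in a direction $\mathbf e_k$. A map $F$ violating the inequality then makes $F\circ\Psi$ incompatible with differentiability.

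The scalar building blocks are distance functions with penalised gaps, as in [BL]. The amount of stretching must match the local slope of $F$. For this we use a quantitative form of Kirchheim's metric differentiation [K], of the kind studied in [AS].

### 1.3. Linear criteria

In Section 6 we give a sufficient condition for finite $n$-sheet cotype in terms of renormings, and an obstruction in terms of trees. For $n=1$ they are complementary. We do not know whether they are complementary for $n\ge2$, so a purely linear description of the condition remains open there.

## 2. Preliminaries

### 2.1. General notation

A metric measure space is a separable metric space with a Radon measure, regarded as an outer measure. Balls are closed. We write $\operatorname{LIP}(f)$ for the Lipschitz constant of $f$ and
$$\operatorname{Lip}(f;z)=\limsup_{y\to z}\frac{\|f(y)-f(z)\|}{d(y,z)},$$
which is $0$ at isolated points.

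Set $\mathbb T_R=\mathbb R/R\mathbb Z$. On $\mathbb T_R$, $|\cdot|$ is the distance to $0$, and on products it is the maximum over the coordinates. Let $\theta_1,\dots,\theta_n$ be the standard basis of $\mathbb R^n$ and $\theta_0=0$. Accordingly, for $x$ in $\mathbb R^n$ or $\mathbb T_1^n$ we set $x_0=0$. A *dyadic number* is an integer power of $2$.

### 2.2. Lipschitz differentiability spaces

A space $(X,d,\mu)$ is a *$Y$-LDS* if it is almost covered by countably many measurable sets $U$, each with a Lipschitz map $\varphi\colon X\to\mathbb R^n$, such that the following holds. For every Lipschitz $f\colon X\to Y$ and a.e. $z\in U$, there is a unique linear $D\colon\mathbb R^n\to Y$ with $\operatorname{Lip}(f-D\circ\varphi;z)=0$. It has analytic dimension $n$ if all charts $\varphi$ take values in $\mathbb R^n$. An LDS is an $\mathbb R$-LDS.

The following facts are collected in [BW, Section 2.2]; they rest on [BS, BL, BES].

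**Proposition 2.1.** *Let $X$ be a $Y$-LDS, $Y\ne0$.*

- (a) *$X$ is an LDS with the same charts. The measure is asymptotically doubling, that is, $\limsup_{r\to0}\mu(B(z,2r))/\mu(B(z,r))<\infty$ a.e. For $E\subseteq X$ and a.e. $z\in E$, we have $d(y,E)=o(d(y,z))$ as $y\to z$.*
- (b) *Every measurable subset is a $Y$-LDS with the restricted charts.*
- (c) *At a.e. point $z$ of a chart, $v\mapsto\operatorname{Lip}(v\cdot\varphi;z)$ is a norm on $\mathbb R^n$.*
- (d) *If a chart of positive measure has dimension at least $1$, then $Y$ has RNP.*
- (e) *If uniformly Lipschitz maps $f_N\colon X\to Y$ converge pointwise to $f$ and $\operatorname{Lip}(f_N;\cdot)\le L$, then $\operatorname{Lip}(f;\cdot)\le L$ a.e.*

The Lebesgue density theorem holds for asymptotically doubling measures. Lipschitz maps from $\mathbb R^n$ to a space with RNP are differentiable a.e. [BeL, Chapter 6].

### 2.3. PI rectifiability

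A space is *PI rectifiable* if it is almost covered by countably many measurable sets that embed biLipschitzly into PI spaces, with absolutely continuous image measures. It is *purely PI unrectifiable* if no subset of positive measure is PI rectifiable.

A *curve fragment* is a continuous map $\gamma$ from a compact set $K\subseteq\mathbb R$ with finite variation $\operatorname{var}\gamma$. Its *gap* is the sum of $d(\gamma(a),\gamma(b))$ over the bounded components $(a,b)$ of $\mathbb R\setminus K$.

Let $r=d(z,y)>0$. The pair $(z,y)$ is *$(C,\alpha,\tau)$-connected* if, for every measurable $E$ with $\mu(E\cap B(z,Cr))<\tau\mu(B(z,Cr))$, some fragment from $z$ to $y$ meets $E$ at most at its endpoints and has $\operatorname{var}\gamma\le Cr$ and $\operatorname{gap}\gamma<\alpha r$. The space is *asymptotically well-connected* if, for each $\alpha\in(0,1)$ and a.e. $z$, there are $C\ge1$ and $\tau>0$ such that $(z,y)$ is $(C,\alpha,\tau)$-connected for all $y\neq z$ near $z$.

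**Theorem 2.2** ([CK, BL, E]; see [BW, Section 2.5]). *For an LDS, the following are equivalent: it is PI rectifiable; it is asymptotically well-connected; it is a $V$-LDS for every $V$ with RNP.*

### 2.4. Two useful lemmas

The first is Lévy's conditional Borel-Cantelli lemma [N, Chapter VII], with a summable error allowed.

**Lemma 2.3.** *Let $(\mathcal F_k)_{k\ge0}$ be a filtration of a probability space and let $X_k\ge0$ be uniformly bounded. Suppose $X_k$ is uniformly within $\epsilon_k$ of an $\mathcal F_k$-measurable function, with $\sum\epsilon_k<\infty$. Then, almost surely, $\sum X_k<\infty$ if and only if $\sum\mathbb E[X_k|\mathcal F_{k-1}]<\infty$.*

The second is a standard capacity estimate.

**Lemma 2.4.** *Let $1\le q<m$, let $N$ be a power of $2$, and let $\phi\colon(\mathbb Z/N\mathbb Z)^m\to Y$ be $1$-Lipschitz. If $\|\phi(a)-\phi(a')\|\ge\lambda\ge8$ for some $a,a'$, then*
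$$\Sigma:=\sum_{z\sim z'}\|\phi(z)-\phi(z')\|^q\ge c(m,q)\lambda^m,$$
*where the sum is over pairs that are neighbours in a coordinate direction.*

*Proof.* For dyadic $r\le N$, let $\phi_r$ be the mean of $\phi$ on $a+\{0,\dots,r-1\}^m$. Summing along coordinate paths and applying Hölder's inequality gives $\|\phi_{2r}-\phi_r\|\le Cr^{1-m/q}\Sigma^{1/q}$. Sum this from a dyadic $r\in(\lambda/8,\lambda/4]$ onwards. It follows that $\phi(a)$ is within $\lambda/4+C\lambda^{1-m/q}\Sigma^{1/q}$ of the global mean. The same holds for $\phi(a')$, and the claim follows. ∎

## 3. Sheet spaces

### 3.1. Sheet cotype

Fix $n\in\mathbb N$. A *scale system* consists of dyadic numbers $R_k,s_k,\delta_k\le1$, $k\in\mathbb N$, with
$$s_k\le4^{-k}R_k,\qquad\delta_k\le4^{-k}s_k,\qquad R_{k+1}\le4^{-k}\delta_k.$$
For $x\in\mathbb T_1^n$, let $\Gamma_k(x)=\{x_0,\dots,x_n\}+\delta_k\mathbb Z\subseteq\mathbb T_{R_k}$. The *sheet space* is the compact space
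$$T=\{(x,(t_k)_k):t_k\in\Gamma_k(x)\text{ for all }k\}$$
with the sup distance.

A *label of level $k$* is a pair $a_k=(i_k,c_k)$ in $A_k=\{0,\dots,n\}\times(\delta_k\mathbb Z/R_k\mathbb Z)$. We call $i_k$ its *type* and $c_k$ its *offset*. A sequence $a$ of labels defines a *sheet* $x\mapsto(x,(x_{i_k}+c_k)_k)$, which is an isometric copy of $\mathbb T_1^n$. We write $(x,a)$ for its point over $x$.

Let $\nu$ be the law of $(x,a)$ when $x$ and all labels are independent and uniform. Almost every point has unique labels. Let $\mathcal F_k$ be generated by $x,a_1,\dots,a_k$.

For $h\in\delta_k\mathbb Z$, adding $h$ to $t_k$ is a measure-preserving isometry $\omega\mapsto\omega+h\mathbf e_k$. For $h\ne0$ set
$$D_k^hF(\omega)=\frac{\|F(\omega+h\mathbf e_k)-F(\omega)\|}{|h|}.$$

**Definition 3.1.** Let $1\le q<\infty$. A Banach space $Y$ has *$n$-sheet cotype $q$* if there is a scale system such that every Lipschitz $F\colon T\to Y$ satisfies $\sum_k(D_k^{s_k}F)^q<\infty$ $\nu$-a.e. It has *finite $n$-sheet cotype* if this holds for some $q$.

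Replacing all $t_j$, $j>k$, by $0$ moves a point of $T$ by at most $R_{k+1}$. Hence $D_k^hF$ is within $2\cdot4^{-k}\operatorname{LIP}(F)$ of an $\mathcal F_k$-measurable function, and Lemma 2.3 applies to its powers.

**Lemma 3.2.** *Let $F$ be Lipschitz and let $h_k\in[\delta_k,s_k]$ be dyadic. Then $\sum(D_k^{h_k}F)^q=\infty$ at almost every point where $\sum(D_k^{s_k}F)^q=\infty$.*

*Proof.* By the triangle inequality, $D_k^{s_k}F$ is at most an average of translates of $D_k^{h_k}F$ in the direction $\mathbf e_k$. So
$$\mathbb E[(D_k^{s_k}F)^q|\mathcal F_{k-1}]\le\mathbb E[(D_k^{h_k}F)^q|\mathcal F_{k-1}].$$
Now apply Lemma 2.3 twice. ∎

### 3.2. Quantitative metric differentiation

**Lemma 3.3.** *Let $F\colon T\to Y$ be $1$-Lipschitz, $\tau<1$ dyadic and $L=256\tau^{-4}$. Let $H_0,\dots,H_L\in[\delta_k,s_k]$ be dyadic with $H_{l+1}\le\tau H_l/16$. Then there are $l<L$ and $E\subseteq T$ with $\nu(E)\le\tau$ such that*
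$$|D_k^hF(\omega)-D_k^{H_l}F(\omega)|\le\tau$$
*whenever $\omega\notin E$, $h\in H_{l+1}\mathbb Z$ and $0<|h|\le\tau H_l/16$.*

*Proof.* The numbers $\int(D_k^{H_l}F)^2\,d\nu$ lie in $[0,1]$. Choose $l$ at which they increase by at most $1/L$. Put $H=H_l$, $h_0=H_{l+1}$ and $b=\tau H/16$, and let $E$ be the set where the conclusion fails.

Fix $\omega$. For $J=[u,u']\subseteq[0,H]$ with endpoints in $h_0\mathbb Z$, set
$$\sigma(J)=\|F(\omega+u'\mathbf e_k)-F(\omega+u\mathbf e_k)\|/|J|.$$
Put $\sigma=\sigma([0,H])$ and
$$\mathcal E(\omega)=\frac{h_0}H\sum_{|J|=h_0}\sigma(J)^2-\sigma^2.$$
Then $\int\mathcal E\,d\nu\le1/L$. For any partition of $[0,H]$ into such intervals, the triangle and Jensen inequalities give
$$\sum|J|(\sigma(J)-\sigma)^2\le\sum|J|\sigma(J)^2-H\sigma^2\le H\mathcal E(\omega).$$

Call $J$ bad if $|\sigma(J)-\sigma|>\tau/2$. The union of the bad intervals is covered by two families of non-overlapping bad intervals, so its length is at most $8H\mathcal E(\omega)/\tau^2$. Hence at most $16H\mathcal E(\omega)/(\tau^2h_0)$ points are endpoints of bad intervals.

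For $u\in h_0\mathbb Z\cap[b,2b)$ we have $|D_k^HF(\omega+u\mathbf e_k)-\sigma|\le\tau/4$. So if $\omega+u\mathbf e_k\in E$, then $u$ is such an endpoint. Integrating in $\omega$ gives $(b/h_0)\nu(E)\le16H/(\tau^2h_0L)$, that is, $\nu(E)\le\tau$. ∎

## 4. Shortcut sheet spaces

In this section $Y$ has RNP and $n$-sheet cotype $q$. We fix a scale system witnessing this and an integer $m>q$.

Let $\mathcal S$ consist of the points $(x,(t_k))$ with $t_k\in\Gamma_k(x)^m\subseteq\mathbb T_{R_k}^m$. A level now has $m$ labels, one for each coordinate of $t_k$. Define sheets, the measure $\mu$ and the filtration $(\mathcal F_k)$ as before, and let $d_0$ be the sup distance.

Put $o_k=(R_k/2,0,\dots,0)$ and $\ell_k=\frac14k^{-1/m}R_k$. We join $0$ to $o_k$ by a shortcut of length $\ell_k$:
$$\varrho_k(t,t')=\min\{|t-t'|,\ |t|+\ell_k+|o_k-t'|,\ |t-o_k|+\ell_k+|t'|\}.$$
Equip $\mathcal S$ with the distance
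$$d(\omega,\omega')=\max\{|x-x'|,\ \sup_k\varrho_k(t_k,t_k')\}\le d_0(\omega,\omega').$$
Both distances induce the same compact topology. Note that $0,o_k\in\Gamma_k(x)^m$ for every $x$.

**Theorem 4.1.** *$(\mathcal S,d,\mu)$ is a purely PI unrectifiable $Y$-LDS of analytic dimension $n$.*

### 4.1. Balls and density points

For small $\rho$, define $k(\rho)$ to be the $k$ with $kR_{k+1}<\rho\le(k-1)R_k$. Call $\omega$ *generic* if $\operatorname{dist}(x_i-x_{i'},\delta_{k-1}\mathbb Z)\ge k^2R_k$ for all $i\ne i'$ and all large $k$. By Borel-Cantelli, almost every point is generic.

**Lemma 4.2.** *The measure $\mu$ is asymptotically doubling for $d$. Moreover, let $\omega$ be generic and $C,\epsilon>0$. For all small $\rho$ the following hold.*

- (a) *Points of $B(\omega,C\rho)$ have the same labels as $\omega$ at all levels below $k(\rho)$.*
- (b) *If $\omega$ is a density point of a measurable set $E$ and $(x',a')\in B(\omega,C\rho)$, then there is $(x'',a'')\in E$ such that $|x''-x'|\le\epsilon\rho$ and $d_0((y,a'),(y,a''))\le\epsilon\rho$ for all $y\in\mathbb T_1^n$.*

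*Proof.* Let $k=k(\rho)$ and $j<k$. Since $C\rho<\ell_j$, the shortcut of level $j$ is not used within $B(\omega,C\rho)$. A change of type at level $j$ would put some $x_i-x_{i'}$ within $2C\rho$ of $\delta_j\mathbb Z\subseteq\delta_{k-1}\mathbb Z$. A change of offset alone would give $\delta_j\le2C\rho$. Both are impossible, which proves (a).

Set
$$V(\rho)=\rho^n\Big(\prod_{j<k}\#A_j\Big)^{-m}\min\{1,\max(\rho,\delta_k)/R_k\}^m.$$
The values of $V$ at comparable scales are comparable. In $B(\omega,\rho)$, the coordinate of level $k$ is within $\rho$ of $t_k$ or $t_k+o_k$. Together with (a), this gives $\mu(B(\omega,\rho))\lesssim V(\rho)$.

For any $(x',a')$, consider the points $(x'',a'')$ satisfying these conditions: $|x''-x'|\le\rho$; the labels agree below level $k$; at level $k$ the types agree and the offsets are within $\rho$. This set has measure $\gtrsim V(\rho)$, and its sheets stay within $\rho$ of the sheet $a'$. Asymptotic doubling follows. Applying the same observation at scale $\epsilon\rho$ gives (b). ∎

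### 4.2. Lipschitz differentiability

Fix a $1$-Lipschitz map $f\colon(\mathcal S,d)\to Y$. As $Y$ has RNP, the derivative $\nabla f(\omega)\colon\mathbb R^n\to Y$ of $f$ along the sheet through $\omega$ exists a.e. It is measurable and separably valued. For nearby points, $x'-x$ denotes the short lift to $\mathbb R^n$.

**Lemma 4.3.** *For a.e. $\omega$,*
$$f(\omega')-f(\omega)=\nabla f(\omega)(x'-x)+o(d_0(\omega,\omega')).$$

*Proof.* By the theorems of Egorov and Lusin, it suffices to consider a density point $\omega=(x,a)$ of a compact set $K$ of generic points on which $\nabla f$ is continuous and differentiability along sheets is uniform. Put $g(\omega')=f(\omega')-\nabla f(\omega)(x'-x)$.

Let $\omega'=(x',a')$, $\rho=d_0(\omega,\omega')$ and $k=k(\rho)$. Call a sheet *nearby* if its point over $x$ is within $d_0$-distance $4\rho$ of $\omega$. By Lemma 4.2(b), each nearby sheet is within $o(\rho)$ of a sheet through a point of $K$ close to $\omega$. Thus $g$ oscillates by $o(\rho)$ on each nearby sheet over $B(x,4\rho)$, uniformly in the sheet.

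It remains to pass from $a$ to $a'$ through boundedly many nearby sheets. The labels below level $k$ agree. Changing all those above level $k$ costs at most $R_{k+1}=o(\rho)$. We change the $m$ labels of level $k$ one at a time. The old and new labels give heights over $x$ that differ by at most $2\rho$.

If their types differ, the two sheets intersect over a point of $B(x,2\rho)$. If their types agree and their offsets differ, then $\delta_k\le2\rho$. In that case we insert a label of another type whose height over $x$ is within $\delta_k$ of the old one. This gives two intersections over $B(x,4\rho)$. Hence $g(\omega')-g(\omega)=o(\rho)$. ∎

Let $J_k(\omega)$ be the distance between the values of $f$ at the two points obtained from $\omega$ by replacing $t_k$ with $0$ and with $o_k$. Then $J_k\le\ell_k$. Put $\Delta_k(\omega)=\operatorname{dist}(t_k,\{0,o_k\})$.

**Lemma 4.4.** *For a.e. $\omega$, we have $J_k(\omega)=o(\max\{\ell_k,\Delta_k(\omega)\})$ as $k\to\infty$.*

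*Proof.* Let $D_{k,l}f$ be the difference quotient with step $s_k$ in the $l$-th coordinate of $t_k$. Fixing the labels of all other coordinates, at every level, leaves a copy of $T$. By Definition 3.1 and Fubini's theorem, $\sum_{k,l}(D_{k,l}f)^q<\infty$ a.e. By Lemma 2.3, the functions
$$G_k=\mathbb E\Big[\sum_l(D_{k,l}f)^q\Big|\mathcal F_{k-1}\Big]$$
have finite sum a.e.

Fix $\epsilon>0$. Let $W_k\in\mathcal F_{k-1}$ be the event that $J_k>\epsilon\ell_k$ for some choice of the labels above level $k$. Suppose that $W_k$ holds and $k$ is large, and fix any labels above level $k$. Since $R_{k+1},s_k=o(\ell_k)$, every coset of $s_k\mathbb Z^m$ in $\Gamma_k(x)^m$ contains two points at which $f$ differs by at least $\epsilon\ell_k/2$. Lemma 2.4, applied to $f/s_k$ on each coset, gives
$$G_k\gtrsim(\epsilon\ell_k/R_k)^m\quad\text{on }W_k.$$

The event $B_k=W_k\cap\{\Delta_k\le\ell_k/\epsilon\}$ lies in $\mathcal F_k$. Its conditional probability given $\mathcal F_{k-1}$ is at most $C_\epsilon(\ell_k/R_k)^m1_{W_k}\le C_\epsilon'G_k$. By Lemma 2.3, almost every point lies in only finitely many $B_k$. Outside $B_k$ we have $J_k\le\epsilon\max\{\ell_k,\Delta_k\}$. ∎

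*Proof of differentiability in Theorem 4.1.* Take a compact set $K$ of generic points on which $\nabla f$ is continuous and the expansion of Lemma 4.3 is uniform. Such sets almost cover $\mathcal S$. Let $\omega$ be a density point of $K$ satisfying Lemma 4.4, and let $\omega'\in K$. Put $\rho=d(\omega,\omega')$ and $k=k(\rho)$.

If $|t_k-t_k'|\le\rho$, then $d_0(\omega,\omega')=\rho$ and Lemma 4.3 applies. Otherwise $\rho\ge\max\{\ell_k,\Delta_k(\omega)\}$. Moreover, one of the two points defining $J_k(\omega)$ is within $d_0$-distance $\rho$ of $\omega$, and the other is within $d_0$-distance $\rho$ of $\omega'$. Expanding at $\omega$ and at $\omega'$ gives
$$\|f(\omega')-f(\omega)-\nabla f(\omega)(x'-x)\|\le J_k(\omega)+o(\rho)=o(\rho).$$

By Lemma 4.2(b), the restriction $\omega'\in K$ can be removed. Moving along the sheet through $\omega$ shows that the differential is unique. So local lifts of $x$, extended to Lipschitz maps into $\mathbb R^n$, form an atlas. ∎

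### 4.3. Pure PI unrectifiability

*End of the proof of Theorem 4.1.* Given $\mathcal F_{k-1}$, the event $|t_k|\le\ell_k$ has probability $\gtrsim1/k$. So it occurs for infinitely many $k$ at almost every point. Let $E$ have positive measure, and let $\omega\in E$ be a generic density point with this property.

For large such $k$, adding $o_k$ to $t_k$ moves $\omega$ by at most $3\ell_k$. By Lemma 4.2(b), there is $\omega'\in E$ with $d(\omega,\omega')\le4\ell_k$ and $|t_k'-o_k|\le2\ell_k$.

Fix $C$. For large $k$, a fragment from $\omega$ to $\omega'$ of variation at most $4C\ell_k$ has its level $k$ coordinate within $R_k/10$ of $0$ or of $o_k$. It visits both regions, and they are at $\varrho_k$-distance at least $\ell_k$. Its gap is therefore at least $\ell_k\ge d(\omega,\omega')/4$.

Thus $(\omega,\omega')$ is not $(C,1/4,\tau)$-connected in $E$ for any $\tau$. By Proposition 2.1(b) and Theorem 2.2, $E$ is not PI rectifiable. ∎

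## 5. PI unrectifiability implies sheet cotype

**Theorem 5.1.** *If a $Y$-LDS of analytic dimension $n\ge1$ is not PI rectifiable, then $Y$ has finite $n$-sheet cotype.*

Passing to a subset, we may assume that the space $X$ is compact and has a single $1$-Lipschitz chart $\varphi\colon X\to\mathbb R^n$. By Theorem 2.2, it is not asymptotically well-connected. So there are $\alpha\in(0,1)$ and a set $A$ of positive outer measure with the following property. For $z\in A$ and any $C,\tau$, there are points $y$ arbitrarily close to $z$ for which $(z,y)$ is not $(C,\alpha,\tau)$-connected.

Shrinking $A$, we find $q\ge1$ and $r_0>0$ such that
$$0<\mu(B(z,2r))\le2^q\mu(B(z,r))\qquad(z\in A,\ r<r_0).$$
Choose a compact set $K_0$ of positive measure in a measurable hull of $A$, so that $\mu(A\cap P)=\mu(P)$ for measurable $P\subseteq K_0$. We may also assume that, for some $\Lambda\ge1$,
$$\operatorname{Lip}(v\cdot\varphi;z)\ge\|v\|_1/\Lambda\qquad(z\in K_0,\ v\in\mathbb R^n).$$
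We shall show that $Y$ has $n$-sheet cotype $q$.

### 5.1. Building blocks

**Lemma 5.2.** *There is $\beta\in(0,1)$ with the following property. Let $P\subseteq K_0$ be compact with $\mu(P)>0$, and let $\eta\in(0,1/2]$ and $\tau>0$. Then there are a compact $K\subseteq P$, a function $w\colon K\to[-\tau,\tau]$, and finitely many pairs $(z_i,y_i)$ with $0<r_i=d(z_i,y_i)\le\tau$, such that:*

- (i) *$\mu(P\setminus K)\le\tau$ and $\operatorname{LIP}(w)\le1/\eta$;*
- (ii) *$K$ is a finite disjoint union of compact sets, called cells, on each of which $w-v\cdot\varphi$ is constant for some $v$ with $\|v\|_1\le1/(n+1)$;*
- (iii) *$Z=P\cap\bigcup_iB(z_i,\alpha r_i/8)$ has measure at least $\beta\eta^q\mu(P)$;*
- (iv) *$|w(z)-w(z')|\ge\beta r_i/\eta$ for $z\in K\cap B(z_i,\alpha r_i/8)$ and $z'\in K\cap B(y_i,\alpha r_i/8)$.*

*Proof.* **One pair.** Fix a small $\tau'>0$. Suppose that $(z,y)$ is not $(1/\eta,\alpha,\tau')$-connected, and put $r=d(z,y)$. By outer regularity, this is witnessed by an open set $U$ with $\mu(U)<\tau'\mu(B(z,r/\eta))$.

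For $\kappa>0$, give a step from $a$ to $a'$ the cost $\eta d(a,a')$ if $a,a'\notin U$ and $d(a,a')\le\kappa$. Give all other steps the cost $d(a,a')$. Let $d_\kappa$ be the infimal cost of chains, so that $\eta d\le d_\kappa\le d$. We claim that $d_\kappa(z,y)\ge\alpha r/2$ for some $\kappa$.

Otherwise, there are chains of cost less than $\alpha r/2$ with $\kappa\to0$. By merging consecutive steps, we may assume that their interior points avoid $U$. Their lengths are at most $r/\eta$, and their steps longer than $\kappa$ have total length at most $\alpha r/2$. Parametrise them by length and take a Hausdorff limit of their graphs. The limit is a fragment from $z$ to $y$, of variation at most $r/\eta$, which meets $U$ at most at its endpoints. Each of its gaps is a limit of steps longer than $\kappa$, so its gap is at most $\alpha r/2$. This contradicts the choice of $U$.

The function $(\alpha r/2-d_\kappa(z,\cdot))^+$ is $1$-Lipschitz and supported in $B(z,r/2\eta)$. It equals $\alpha r/2$ at $z$ and $0$ at $y$, and it is locally $\eta$-Lipschitz on $X\setminus U$.

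**Many pairs.** For each density point $z\in A\cap P$ of $P$, choose such a pair with $r$ very small and with $P$ filling at least half of $B(z,\alpha r/8)$. The $5r$-covering lemma gives finitely many disjoint balls $B_i=B(z_i,r_i/\eta)$ with $\sum\mu(5B_i)\ge\mu(P)/2$. By doubling,
$$\mu(Z)\ge\tfrac14(\alpha\eta/80)^q\mu(P).$$

Let $u$ be the maximum of the corresponding functions, and let $U$ now be the union of the corresponding open sets. Then $\mu(U)\le\tau'\mu(X)$. Put
$$w_0=\frac u{(n+1)\Lambda\eta}.$$
We have $\operatorname{LIP}(w_0)\le1/2\eta$, and $w_0$ is uniformly small if the $r_i$ are. For $z,z'$ as in (iv), $u(z)-u(z')\ge\alpha r_i/4$. By Proposition 2.1(a), $\operatorname{Lip}(u;\cdot)\le\eta$ a.e. outside $U$. Hence the differential of $w_0$ has $\ell_1$ norm at most $1/(n+1)$ a.e. on $P\setminus U$.

**Rounding.** Fix a small $\epsilon\le1/2$. By Egorov's theorem, all but an arbitrarily small part of $P\setminus U$ is a finite disjoint union of compact sets on each of which $g=w_0-v\cdot\varphi$ is $\epsilon$-Lipschitz, for some $v$ with $\|v\|_1\le1/(n+1)$. Let $\lambda>0$ be less than half the distance between any two of these sets.

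On each set, choose a constant $a$ such that $\operatorname{dist}(g+a,\lambda\mathbb Z)<\epsilon\lambda$ on at most a fraction $2\epsilon$ of the set. This is possible by averaging in $a$. Discard that part, and on the rest put
$$w=v\cdot\varphi+\lambda\lfloor(g+a)/\lambda\rfloor-a.$$
Then $w_0-\lambda\le w\le w_0$. Points of one set with different integer parts are at distance at least $2\lambda$. It follows that $w-w_0$ is $1/2$-Lipschitz. The level sets of the integer part are the cells. All the claims follow once $\tau',\epsilon,\lambda$ and the $r_i$ are small enough. ∎

### 5.2. Choice of scales

We construct dyadic numbers $H_j$ and compact sets $K_j$ by induction, starting with $H_1=1$. Given $H_j$ and $K_{j-1}$, put $b_j=2^{-j-4}H_j$.

Choose a finite family $\mathcal P_j$ of disjoint compact subsets of $K_{j-1}$, called *pieces*, of positive measure and diameter at most $4^{-j}b_j$. We require that they cover $K_{j-1}$ up to measure $4^{-j}\mu(K_0)$. We also require that each is contained in, or disjoint from, every piece and every set $Z$ from the earlier steps.

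For each $P\in\mathcal P_j$ and each dyadic $\eta\in[4^{-j},1/2]$, apply Lemma 5.2 to obtain $K_{P,\eta}$, $w_{P,\eta}$ and $Z_{P,\eta}$. Take $\tau\le4^{-j}b_j$ so small that $2\tau$ is less than the distance between any two pieces, and that
$$K_j=\bigcup_{P\in\mathcal P_j}\bigcap_\eta K_{P,\eta}$$
covers the pieces up to measure $4^{-j}\mu(K_0)$. Finally, choose $H_{j+1}\le4^{-j}b_j$ smaller than the distance between any two pieces, and between any two cells of the same $K_{P,\eta}$.

The set $K=\bigcap K_j$ has positive measure. Put $j_1=1$ and $j_{k+1}=j_k+2+2^{4k+8}$. Then
$$R_k=H_{j_k},\qquad s_k=H_{j_k+1},\qquad\delta_k=H_{j_{k+1}-1}$$
is a scale system. Let $T$ be its sheet space.

Suppose, for a contradiction, that some $1$-Lipschitz $F\colon T\to Y$ has $\sum(D_k^{s_k}F)^q=\infty$ on a set of positive measure. Apply Lemma 3.3 at level $k$, with $\tau=2^{-k}$, to the scales $H_{j_k+1},\dots,H_{j_{k+1}-1}$. It selects a scale $H_{j(k)}$, with $j(k)>k$, and a set $E_k$ with $\nu(E_k)\le2^{-k}$. Put
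$$g_k=D_k^{H_{j(k)}}F.$$
By Lemma 3.2, $\sum g_k^q=\infty$ on a set of measure $\pi>0$. Set $\epsilon=\beta/100$, and choose $k_0$ with $2^{-k_0}\le\epsilon$ and $6\cdot2^{-k_0}<\pi$.

### 5.3. A random map into the sheet space

We approximate affine functions by the usual stepped hyperplanes. For a probability vector $p=(p_0,\dots,p_n)$, $x\in\mathbb R^n$ and $B\in\mathbb R$, put
$$\Theta_k(p,x,B)=\min\Big\{t\in\mathbb R:\sum_{i=0}^np_i\delta_k\Big\lfloor\frac{t-x_i}{\delta_k}\Big\rfloor\ge B\Big\}.$$
The following properties are immediate from the definition.

- The function $\Theta_k$ takes values in $\{x_0,\dots,x_n\}+\delta_k\mathbb Z$ and is $1$-Lipschitz in $x$.
- We have $0\le\Theta_k-B-\sum_ip_ix_i\le\delta_k$. Adding $\delta_k$ to $B$ adds $\delta_k$ to $\Theta_k$.
- If the $x_i$ are distinct modulo $\delta_k$, each point of $x_i+\delta_k\mathbb Z$ is attained for an interval of values $B$ of length $p_i\delta_k$.

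We now define $\Psi(z)=(x(z),(t_k(z)))\in T$ for $z\in K$. The coordinates are constructed as real numbers and then reduced modulo their periods. All random choices are independent.

Let $x(z)=\varphi(z)+x_*$, with $x_*$ uniform in $[0,1)^n$, and write $\bar x=\frac1{n+1}\sum_{i=0}^nx_i$. For $k<k_0$, define $t_k$ by a single uniformly chosen label.

Let $k\ge k_0$, $j=j(k)$ and $b=b_j$. Choose uniformly
$$c'\in b\mathbb Z\cap[0,R_k),\qquad c''\in[0,b),\qquad\sigma\in\{-1,1\}.$$
For each $P\in\mathcal P_j$ meeting $K$, fix a non-random point $z_P\in P\cap K$. Let $\omega_P\in T$ have coordinates $x(z_P),t_1(z_P),\dots,t_{k-1}(z_P)$, followed by $\delta_k\lfloor(\bar x(z_P)+c')/\delta_k\rfloor$, followed by zeros. Let $\eta_P$ be the least dyadic number with
$$\eta_P\ge\epsilon\big(g_k(\omega_P)+2^{-k}\big).$$
Then $4^{-j}\le\eta_P\le4\epsilon$, and $\eta_P$ does not depend on $c''$ or $\sigma$. Put $w=w_{P,\eta_P}$ on $P\cap K$.

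On a cell of $w$ with slope $v$, let
$$p_i=\tfrac1{n+1}+\sigma v_i\quad(1\le i\le n),\qquad p_0=\tfrac1{n+1}-\sigma\sum_iv_i.$$
This is a probability vector. The number $B=c'+c''+\sigma(w(z)-v\cdot x(z))$ is constant on the cell. Put $\tilde t_k(z)=\Theta_k(p,x(z),B)$. Then
$$0\le\tilde t_k(z)-\bar x(z)-c'-c''-\sigma w(z)\le\delta_k.\tag{5.1}$$
Finally, let $t_k(z)$ be the element of $\tilde t_k(z)+b\mathbb Z$ that lies in $\bar x(z)+c'+[0,b)$.

**Lemma 5.3.** *For each $z\in K$, the point $\Psi(z)$ has law $\nu$.*

*Proof.* The point $x(z)$ is uniform modulo $\mathbb Z^n$. Condition on all choices before level $k$, and on $c'$ and $\sigma$. Then $B$ is uniform modulo $b$. So $t_k(z)$ takes each value of type $i$ in $\bar x(z)+c'+[0,b)$ with probability $p_i\delta_k/b$. Averaging over $\sigma$ replaces $p_i$ by $1/(n+1)$. Averaging over $c'$ then gives the uniform law on $\Gamma_k(x(z))$. ∎

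If $c''\in[2^{-k}b,(1-2^{-k})b]$, then $t_k=\tilde t_k$ on all of $K$, by (5.1). This condition fails with probability $2^{1-k}$. By Lemma 5.3, Fubini's theorem and the choice of $k_0$, we can fix a realisation and a compact set $S\subseteq K$ of positive measure such that:

- $t_k=\tilde t_k$ for all $k\ge k_0$;
- $\Psi(z)\notin E_k$ for all $z\in S$ and $k\ge k_0$;
- $\sum_kg_k(\Psi(z))^q=\infty$ for all $z\in S$.

### 5.4. The contradiction

Put $f=F\circ\Psi$ on $S$. Call a pair $z,z'\in K$ *active at level $k\ge k_0$* if its points lie in the same piece $P\in\mathcal P_{j(k)}$, but in different cells of $w_{P,\eta_P}$. In that case
$$H_{j(k)+1}\le d(z,z')<H_{j(k)},$$
so a pair is active at no more than one level. If it is not active at level $k$, then
$$|t_k(z)-t_k(z')|\le3d(z,z').\tag{5.2}$$
Within a cell, this holds because $\Theta_k$ is $1$-Lipschitz in $x$. Between different pieces, it follows from (5.1), since both $\delta_k$ and $2\sup|w|$ are at most $d(z,z')$.

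Let $z\in P\cap K$, with $P\in\mathcal P_{j(k)}$. The pair $z,z_P$ is not active at any level below $k$. Hence $\Psi(z)$ is within $2b_{j(k)}$ of $\omega_P$. As $g_k$ is $2/H_{j(k)}$-Lipschitz, we get $|g_k(\Psi(z))-g_k(\omega_P)|\le2^{-k}/4$. Therefore
$$\tfrac12\epsilon\big(g_k(\Psi(z))+2^{-k}\big)\le\eta_P\le3\epsilon\big(g_k(\Psi(z))+2^{-k}\big).\tag{5.3}$$

**Lemma 5.4.** *Let $z,z'\in S$ be active at level $k$, and put $h=\sigma(w(z')-w(z))$. Then*
$$\Big|\,\|f(z)-f(z')\|-g_k(\Psi(z))|h|\,\Big|\le2^{-k}|h|+4d(z,z').$$

*Proof.* Choose $h'\in H_{j(k)+1}\mathbb Z$ with $|h-h'|\le d(z,z')/2$ and $|h'|\le b_{j(k)}$. By (5.1) and (5.2), $\Psi(z')$ is within $3d(z,z')$ of $\Psi(z)+h'\mathbf e_k$. Since $\Psi(z)\notin E_k$, the claim follows from Lemma 3.3. ∎

**Lemma 5.5.** *The map $f$ is Lipschitz, and $\operatorname{Lip}(f;\cdot)\le3$ a.e. on $S$.*

*Proof.* For a pair that is active at no level, (5.2) gives $\|f(z)-f(z')\|\le3d(z,z')$. For an active pair, $|h|\le d(z,z')/\eta_P$. So Lemma 5.4 and (5.3) give $\operatorname{LIP}(f)\le2/\epsilon+4$.

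Define $f_N$ in the same way as $f$, but with $t_k$ replaced by $0$ for $k>N$. Then $\|f_N-f\|_\infty\le R_{N+1}$. By (5.2), $f_N$ is $3$-Lipschitz on pairs at distance less than $\delta_N$. Thus the $f_N$ are uniformly Lipschitz and $\operatorname{Lip}(f_N;\cdot)\le3$. Since $S$ is a $Y$-LDS, Proposition 2.1(e) applies. ∎

*Proof of Theorem 5.1.* For $k\ge k_0$, call $P\in\mathcal P_{j(k)}$ *steep* if it meets $K$ and $g_k(\omega_P)\ge3\cdot2^{-k}$. Let $Z_k$ be the union of the sets $Z_{P,\eta_P}$ over the steep pieces.

Let $\mathcal G_k$ be the finite $\sigma$-algebra on $K_0$ generated by the pieces of steps $j\le j(k+1)$ and the sets $Z_{P,\eta}$ of steps $j<j(k+1)$. Then $Z_k\in\mathcal G_k$, and each $P\in\mathcal P_{j(k)}$ is an atom of $\mathcal G_{k-1}$. By Lemma 5.2(iii), the conditional probability of $Z_k$ given $\mathcal G_{k-1}$ is at least $\beta\eta_P^q$ on each steep $P$.

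For $z\in S$, the levels at which its piece is not steep have $g_k(\Psi(z))\le4\cdot2^{-k}$. So, by (5.3), these conditional probabilities have infinite sum at $z$. By Lemma 2.3, almost every $z\in S$ lies in infinitely many $Z_k$.

Take such a $z$ at which $d(y,S)=o(d(y,z))$. For large $k$ with $z\in Z_k$, let $P$ be its piece and let $(z_i,y_i)$ be the pair with $z\in B(z_i,\alpha r_i/8)$. There is $z'\in S\cap B(y_i,\alpha r_i/8)$. We have $d(z,z')\le5r_i/4$, so $z'\in P$. By Lemma 5.2(iv),
$$|w(z)-w(z')|\ge\beta r_i/\eta_P\ge25r_i.$$
The two points cannot lie in the same cell, so the pair is active.

Steepness gives $g_k(\Psi(z))\ge2\cdot2^{-k}$. Hence, by (5.3), $g_k(\Psi(z))-2^{-k}\ge\eta_P/9\epsilon$. Lemma 5.4 now yields
$$\|f(z)-f(z')\|\ge\frac{\beta r_i}{9\epsilon}-4d(z,z')\ge4d(z,z').$$
Thus $\operatorname{Lip}(f;\cdot)\ge4$ a.e. on $S$, contradicting Lemma 5.5. ∎

*Proof of Theorem 1.1.* It is clear that (2) implies (1). Theorem 5.1 and Proposition 2.1(d) show that (1) implies (3). Theorem 4.1 shows that (3) implies (2). ∎

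## 6. Linear criteria for sheet cotype

For $\theta\in\mathbb R^n$ and $y\in Y$, let $\theta\otimes y$ be the operator $v\mapsto(\theta\cdot v)y$.

### 6.1. Convexity

The next proof follows the pattern of Pisier's martingale inequality for uniformly convex spaces [P2, Chapter 10].

**Proposition 6.1.** *Suppose that $Y$ has RNP. Suppose also that, for some $q\ge1$ and $c>0$, the operators $\mathbb R^n\to Y$ carry an equivalent norm satisfying*
$$\mathbb E_\theta\|\xi+\theta\otimes y\|^q\ge\|\xi\|^q+c\|y\|^q\tag{6.1}$$
*for all $\xi$ and $y$, where $\theta$ is uniform on the Euclidean unit sphere. Then $Y$ has $n$-sheet cotype $q$, for every scale system.*

*Proof.* The simplex with vertices $\theta_0,\dots,\theta_n$ contains a sphere around its barycentre $\bar\theta$. By convexity, (6.1) implies
$$\frac1{n+1}\sum_{i=0}^n\|\xi+\theta_i\otimes y\|^q\ge\|\xi+\bar\theta\otimes y\|^q+c'\|y\|^q.\tag{6.2}$$

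Let $F\colon T\to Y$ be $1$-Lipschitz, and let $\nabla F$ be its derivative along sheets. At level $k$, put $r=2^{-k}s_k$. Partition $\mathbb T_{R_k}$ into half-open arcs of length $s_k$ with endpoints in $\delta_k\mathbb Z$. Let $\mathcal A_k$ be generated by:

- the dyadic cube $Q\ni x$ of side $r$, whose lower corner we call $x^Q$;
- the labels below level $k$;
- the arc $I$ containing $x^Q_{i_k}+c_k$.

Let $\mathcal B_k$ be generated by $\mathcal A_k$ and $i_k$. Then $\mathcal A_k\subseteq\mathcal B_k\subseteq\mathcal A_{k+1}$, and $i_k$ is uniform given $\mathcal A_k$.

Fix an atom of $\mathcal A_k$. For $t\in\delta_k\mathbb Z$, let $G(x,t)$ be the value of $F$ at the point with the given earlier labels, with $t_k=t$, and with later coordinates $0$. Extend $G$ piecewise linearly in $t$. It is $1$-Lipschitz in each of $x$ and $t$, and it approximates $F$ within $O(\delta_k)$ on these sheets. If $I=[t_0,t_0+s_k)$, put
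$$y_k=\big(G(x^Q,t_0+s_k)-G(x^Q,t_0)\big)/s_k.$$

Integrate along segments in the direction $\theta_l$. Up to an error $O(r/s_k+\delta_k/r)=O(2^{-k})$, the mean of $\partial_lF$ over the part of the atom of type $i$ equals the mean of
$$r^{-1}\big[G(x+r\theta_l,\ t+r\,\theta_i\cdot\theta_l)-G(x,t)\big]$$
over $t\in I$ and $x$ in the corresponding face of $Q$. For $x'\in\overline Q$, the mean over $t\in I$ of $r^{-1}[G(x',t+r)-G(x',t)]$ is $y_k+O(2^{-k})$. Consequently
$$\mathbb E[\nabla F|\mathcal B_k]=\xi_k+\theta_{i_k}\otimes y_k+O(2^{-k}),$$
where $\xi_k$ and $y_k$ are bounded and $\mathcal A_k$-measurable. By (6.2),
$$c'\mathbb E\|y_k\|^q\le\mathbb E\|\mathbb E[\nabla F|\mathcal B_k]\|^q-\mathbb E\|\mathbb E[\nabla F|\mathcal A_k]\|^q+O(2^{-k}).$$
Summing and using Jensen's inequality, we obtain $\sum_k\mathbb E\|y_k\|^q<\infty$.

The average of $\mathbb E\|y_k\|^q$ over all choices of the arcs is $\int(D_k^{s_k}F)^q\,d\nu+O(2^{-k})$. Choosing at each level arcs that are at least as good as this average completes the proof. ∎

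### 6.2. Trees

Let $\Sigma=\{0,\pm\theta_1,\dots,\pm\theta_n\}$. Say that $Y$ has the *$n$-fold tree property* if there is $C$ such that, for every $N$, there are vectors $y_u$, indexed by the words $u$ over $\Sigma$ of length less than $N$, with
$$1\le\|y_u\|\le C,\qquad\Big\|\sum_{k=1}^lu_k\otimes y_{u_1\cdots u_{k-1}}\Big\|\le C$$
for all words $u_1\cdots u_l$ with $l\le N$.

**Proposition 6.2.** *A space with the $n$-fold tree property does not have finite $n$-sheet cotype.*

*Proof.* Fix a scale system and a block $\mathcal I$ of $N$ consecutive levels, starting at a large $k_1$. Put $\psi_k=|t_k|$ and $\lambda_k=2^{-k}\delta_k$. Let $\zeta_k$ be the minimum of $\operatorname{dist}(t_k,\frac12R_k\mathbb Z)$ and the numbers $\operatorname{dist}(x_i-x_{i'},\delta_k\mathbb Z)$, $i\ne i'$. This function is $2$-Lipschitz. Where $\zeta_k>0$, the label of level $k$ is unique and $\psi_k$ has a gradient $\sigma_k\in\Sigma$ along sheets.

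Let $\chi_k$ be the minimum of $1$ and the numbers $(\zeta_j/\lambda_j-1)^+$ for $j\in\mathcal I$, $j<k$. Define
$$F_{\mathcal I}=\sum_{k\in\mathcal I}\chi_k\psi_k\,y_{\sigma_{k_1}\cdots\sigma_{k-1}},$$
where a term is $0$ if $\chi_k=0$.

We claim that $\operatorname{LIP}(F_{\mathcal I})$ is bounded independently of $\mathcal I$. Let $\omega,\omega'$ be at distance $\rho$. The terms with $R_k<\rho$ contribute $O(\rho)$. Let $k^*$ be the last level with $R_k\ge\rho$ at which $\chi_k$ is non-zero at one of the two points, if there is one.

For $j\in\mathcal I$ with $j<k^*$, one of the points has $\zeta_j>\lambda_j\ge2^j\rho$. So the two points share $\sigma_j$, and $\psi_j(\omega)-\psi_j(\omega')=\sigma_j\cdot(x-x')$. The changes in the cutoffs contribute $O(\rho\sum_kR_k/\lambda_{k-1})=O(\rho)$. The change in $\psi_{k^*}$ contributes $O(\rho)$. What remains is
$$\sum_{k<k^*}\chi_k(\omega)\,\big(\sigma_k\cdot(x-x')\big)\,y_{\sigma_{k_1}\cdots\sigma_{k-1}}.$$
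Since $\chi_k$ is non-increasing in $k$, this is $O(\rho)$ by summation by parts and the tree property. The claim follows.

Outside a set of measure $O(2^{-k_1})$, every $j\in\mathcal I$ has $\zeta_j\ge2\lambda_j$ and $\operatorname{dist}(t_j,\frac12R_j\mathbb Z)>s_j$. At such a point, adding $s_k$ to $t_k$ leaves the earlier terms unchanged. It changes the $k$-th term by at least $s_k$ in norm, and the later terms by $O(R_{k+1})$. So $D_k^{s_k}F_{\mathcal I}\ge1/2$ for all $k\in\mathcal I$.

Take consecutive blocks $\mathcal I_b$ of length $2^{b^2}$, and put $F=\sum_b2^{-b}F_{\mathcal I_b}$. This map is Lipschitz, and each $t_k$ enters at most one summand. By Borel-Cantelli, $\sum_k(D_k^{s_k}F)^q=\infty$ a.e., for every $q$. ∎

We use two of James' characterisations of superreflexivity [J]; see [P2, Chapter 11]. If $Z$ is not superreflexive, then:

- there is $\epsilon>0$ such that its unit ball contains dyadic trees $(x_u)$ of every finite depth, with $x_u=(x_{u+}+x_{u-})/2$ and $\|x_{u+}-x_{u-}\|\ge\epsilon$;
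- for every $M$ there are $z_1,\dots,z_M\in Z$ and $z_1^*,\dots,z_M^*\in Z^*$, all of norm at most $1$, with $z_a^*(z_b)=\frac121_{a\le b}$.

**Lemma 6.3.** *If $Z$ is not superreflexive, then it has the $1$-fold tree property. Moreover, some separable reflexive quotient of $\ell_2(Z)$ has the $n$-fold tree property for every $n$.*

*Proof.* For the first claim, take $y_u=(x_{u'+}-x_{u'-})/\epsilon$, where $u'$ is $u$ with its zeros deleted.

For the second, fix $n$ and $N$. Order the words over $\Sigma$ of length at most $N$ lexicographically, so that the words beginning with a given word form an interval. Taking differences of James' functionals, we obtain vectors $z_u$ of norm at most $1$ and functionals $\phi_u$ of norm at most $4$, such that $\phi_u(z_{u'})$ is $1$ if $u'$ begins with $u$ and $0$ otherwise.

Let $W$ be the set of words of length less than $N$, and let $1_u$, $u\in W$, be the standard basis of $\mathbb R^W$. Define $Q\colon\ell_2^n(Z)\to\mathbb R^W$ by
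$$Q(z^1,\dots,z^n)(u)=\sum_{i=1}^n\big(\phi_{u\theta_i}-\phi_{u(-\theta_i)}\big)(z^i).$$
If $z_{u_1\cdots u_l}$ is placed in the $i$-th entry and $0$ in the others, its image is
$$\sum_{k=1}^l(u_k\cdot\theta_i)\,1_{u_1\cdots u_{k-1}}.$$

Each $1_u$ is a difference of two such sums, so $Q$ is onto. Let $Y_{n,N}$ be $\mathbb R^W$ with the quotient norm. The displayed sums have norm at most $1$, and $1/(8\sqrt n)\le\|1_u\|\le2$. Thus $y_u=8\sqrt n\,1_u$ is a tree of depth $N$ whose constant depends only on $n$. The space $(\bigoplus_{n,N}Y_{n,N})_{\ell_2}$ has the required properties. ∎

### 6.3. Proof of Theorem 1.2

(1) A superreflexive space has RNP and an equivalent norm that is uniformly convex of power type [P2, Chapters 10 and 11]. This is (6.1) for $n=1$. A non-superreflexive space fails to have finite $1$-sheet cotype, by Lemma 6.3 and Proposition 6.2. Now apply Theorem 1.1.

(2) A complex space is uniformly PL-convex of power type $q$ if
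$$\frac1{2\pi}\int_0^{2\pi}\|x+e^{is}y\|^q\,ds\ge\|x\|^q+c\|y\|^q$$
for some $c>0$ and all $x,y$. For $n\ge2$, put
$$\|\xi\|^q=\sum_{1\le l\ne l'\le n}\|\xi\theta_l+i\,\xi\theta_{l'}\|^q.$$
This is an equivalent norm. Any two coordinates of a uniform point on the sphere have a rotation invariant joint law, so (6.1) holds. Proposition 6.1 and Theorem 1.1 give the examples.

The spaces $\ell_1$ and $S_1$ have RNP, and they are uniformly PL-convex of power type $2$ by Haagerup's inequality for duals of $C^*$-algebras [DGT]. They are not superreflexive, so (1) excludes $n=1$.

(3) By Pisier and Xu [PX] (see [P2, Chapter 12]), there is a non-reflexive space $Z$ of type $2$ and cotype $q$. The space $\ell_2(Z)$ has the same type and cotype. Type passes to quotients. Cotype passes to quotients by subspaces of non-trivial type [P1]. Hence the space $Y$ given by Lemma 6.3 has type $2$ and cotype $q$.

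By Proposition 6.2, $Y$ fails to have finite $n$-sheet cotype for every $n$. By Theorem 1.1, every chart of positive dimension in a $Y$-LDS is PI rectifiable. Charts of dimension $0$ consist almost entirely of isolated points [BW, Section 2.2], so they are PI rectifiable as well. ∎
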